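# Size-minimizing currents and sliding minimizers exist for every wire frame

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma\subset\mathbb R^n$ be a $C^{1,\alpha}$ link or, more generally, a piecewise $C^{1,\alpha}$ graph. We prove that every integral cycle in $\Gamma$ bounds an integral $2$-current of least size. We also prove that David's sliding Plateau problem has a solution for every initial surface of finite topological type, and that every limit of a minimizing sequence becomes a competitor after a set of finite length is added. We assume no convexity and no restriction on the codimension.

## 1. Introduction

Fix $n\ge3$ and $0<\alpha\le1$, and write $|E|=\mathcal H^2(E)$. A *wire* $\Gamma\subset\mathbb R^n$ consists of finitely many vertices and finitely many compact embedded $C^{1,\alpha}$ arcs joining them. The arcs meet only at endpoints and leave each vertex in distinct directions. Smooth links and the edge frames of polyhedra are wires.

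The *size* $\mathbf S(T)$ of an integral $2$-current is the area of the set where its multiplicity is nonzero. Size, unlike mass, allows the singularities of soap films. It does not control multiplicities, so the Federer–Fleming compactness theorem does not apply.

**Theorem A.** *Let $\Sigma$ be an integral $1$-cycle supported in a wire. Among integral currents $T$ with $\partial T=\Sigma$ there is one of least size. It can be chosen with bounded multiplicity.*

Next let $P_0\subset P$ be compact subsets of a Euclidean space, and let $f_0:P_0\to\Gamma$ be continuous. A *competitor* is a Lipschitz map $f:P\to\mathbb R^n$ such that $f(P_0)\subset\Gamma$ and $f|_{P_0}$ is homotopic to $f_0$ in $\Gamma$. David's sliding problem [D2] is to minimize $|f(P)|$ when $P\subset\mathbb R^n$, $P_0=P\cap\Gamma$ and $f_0$ is the inclusion. We say that $(P,P_0)$ has *finite type* if it is homotopy equivalent to a finite simplicial pair of dimension at most two.

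**Theorem B.** *Let $\Gamma$ be a wire and let $(P,P_0)$ have finite type. Then $|f(P)|$ attains its minimum among competitors. Moreover, every minimizing sequence $f_j$ has a subsequence such that $\mathcal H^2\llcorner f_j(P)\rightharpoonup\mathcal H^2\llcorner K$, where $K$ is compact, and there is a minimizer whose image is the union of $K$ and a set of finite length.*

For example, every smooth knot bounds a Lipschitz disc whose image has least area, counted without multiplicity. Theorem B also proves the conjecture of De Lellis, Ghiraldin and Maggi [DGM, Remark 8] for two-dimensional films of finite type spanning a wire (see Remark 8.3).

### Previous results

Morgan [M] proved that size-minimizing hypersurfaces exist when the boundary lies on the boundary of a convex body. De Pauw and Hardt [DH] studied penalized problems. De Pauw [DP] and Fang [F] found minimizing *sets* for Čech homology with integer coefficients, but these were not known to carry a current of finite mass. The existence of size minimizers is recorded in [F] as open even for smooth curves in $\mathbb R^3$.

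For the sliding problem, [DGM], [DDG] and [La] show that minimizing sequences converge to minimal sets, without showing that the limit is a competitor. The best existence theorem I know for curves is due to David and Labourie [DL]. It treats disjoint closed curves with "good access" to the complement of their convex hull, such as curves on the boundary of a convex body in $\mathbb R^3$. That hypothesis excludes triple junctions running along $\Gamma$, which the boundary regularity theory of [D3] does not describe. The authors express the hope that it can be removed. De Lellis and Glaudo [DG] have classified the minimal cones in $\mathbb R^3$ that contain a boundary line, but do not address the local structure of the film.

Theorems A and B remove the convexity and access hypotheses and allow wires with vertices. They concern only two-dimensional films. Also, [DL] allows an arbitrary compact initial set, and I do not know whether finite type can be dropped from Theorem B.

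### Method

We do not classify the local shapes near a boundary triple junction. Instead we show that all the unknown topology lies in *blocks* strung along the wire and separated by tree-shaped cross-sections (§§3–4). We then prove uniqueness of tangent cones (§5), and show that the blocks have finitely many combinatorial types (§6). This gives Theorem A (§7). For Theorem B, a group-theoretic argument shows that only finitely many blocks obstruct the construction of a parametrization (§8).

Several ideas are borrowed. The off-centre monotonicity formula goes back to [EWW] and, for minimal sets, to David. The vector field in Lemma 3.4 is Simon's [Si]. Section 5 combines an epiperimetric competitor (see [T], [W]) with a Łojasiewicz inequality, in the spirit of [ESV]. Lemma 8.1 is a form of Kneser–Haken finiteness (compare [Du], [Se]). Composing local maps into a global one follows [DL].

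## 2. Preliminaries

We write $U_s(A)$ for the $s$-neighbourhood of $A$. We set $\theta_E(p,r)=|E\cap B(p,r)|/\pi r^2$, and denote its limits by $\theta_E(p)$ and $\theta_E(\infty)$. The components of a vector $\xi$ tangent and normal to $E$ are $\xi^T$ and $\xi^\perp$. Convergence $E_j\to E$ means weak convergence of the area measures. We pass to subsequences without relabelling.

Let $L=\mathbb Re$ be a line, with $|e|=1$. A *book* is a finite union of half-planes bounded by $L$, called *pages*. The symbol $\mathbf Y$ denotes a book with three pages at $120^\circ$, and a *Y-cone* is a set congruent to $\mathbf Y$.

We use two known facts about two-dimensional Almgren minimal sets in an open set. We always take such a set to be the support of its area measure. It is then a stationary varifold of multiplicity one.

**(F1)** ([La, Theorem 3.3 and Corollary 4.1]; see also [DGM], [DDG].) A sequence of Almgren minimal sets with locally bounded area subconverges to an Almgren minimal set. So does a minimizing sequence in a class that has finite infimum and is stable under compactly supported Lipschitz deformations in the open set.

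**(F2)** ([A], [T], [Si], [D1].) Call $w\in E$ *regular* if some tangent cone at $w$ is a plane or a Y-cone. Suppose that $E_j\to E$ are Almgren minimal and $w$ is regular. Then, near $w$ and for large $j$, the sets $E$ and $E_j$ are images of that cone under diffeomorphisms with uniform $C^{1,\beta}$ bounds. In particular, sheets and triple curves converge in $C^1$.

An Almgren minimal cone is regular away from its vertex, so its link is a finite geodesic net with triple junctions. If the cone is not a plane, its density is at least $3/2$, with equality only for Y-cones. By (F1) and (F2), there is $\eta_0>0$ such that nonregular points have density at least $3/2+\eta_0$.

### Minimality at the boundary

Let $\Gamma$ be a wire or a blow-up limit of one. Let $E$ be a closed set of locally finite area, equal to the support of its area measure. We call $E$ *$\Gamma$-minimal* if
$$|E\cap S|\le|\phi(E\cap S)|$$
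whenever $S$ is a bounded Borel set and $\phi:\mathbb R^n\to\mathbb R^n$ is Lipschitz and equal to the identity on $\Gamma\cup(E\setminus S)$. We call $E$ *wet* if it contains all nonisolated points of $\Gamma$. Lipschitz maps into $\mathbb R^n$ are extended by Kirszbraun's theorem when needed.

A *graph* in $\mathbb R^n$ means a bi-Lipschitz image $\mathcal G$ of a finite $1$-complex. It is a Lipschitz neighbourhood retract. Hence, for small $s$, there are uniformly Lipschitz maps $\pi_s$ that fix $\mathcal G$, fix the complement of $U_{2s}(\mathcal G)$, and send $U_s(\mathcal G)$ into $\mathcal G$. Given a Lipschitz map $\phi$, put $d=\min\{1,\operatorname{dist}(\cdot,\mathcal G)/s\}$ and
$$\tilde\phi=(1-d)\,\pi_s+d\,\phi\circ\pi_s. \tag{2.1}$$
This map fixes $\mathcal G$. It sends $U_s(\mathcal G)$ into the *swept set* $\bigcup_{z\in\mathcal G}[z,\phi(z)]$.

Use (2.1) with $\mathcal G=\Gamma$, cutting off far away if $\Gamma$ is unbounded, and let $s\to0$. We find that the minimality inequality holds for compactly supported deformations that move $\Gamma$, provided the area of the swept set is added to its right side. Applying this to $\phi=\mathrm{id}+\varepsilon V$ gives
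$$\int_E\operatorname{div}_EV=\int_\Gamma \mathbf f\cdot V, \tag{2.2}$$
where the *force* $\mathbf f$ is normal to $\Gamma$ and $|\mathbf f|\le1$. The usual radial test fields give
$$\pi\theta_E(p,R)-\pi\theta_E(p,r)=\int_{E\cap B(p,R)\setminus B(p,r)}\frac{|(z-p)^\perp|^2}{|z-p|^4}-\int_r^R\frac{ds}{s^3}\int_{\Gamma\cap B(p,s)}\mathbf f\cdot(z-p). \tag{2.3}$$
For $p\in\Gamma$ it follows that $\theta_E(p,r)+Cr^\alpha$ is nondecreasing while the ball meets only edges through $p$. When $\Gamma=L$, we may take $C=0$.

A *global set* is a wet $L$-minimal set $F$ with $\theta_F(\infty)<\infty$. For $p\notin L$, formula (2.3) becomes
$$\theta_F(\infty)-\theta_F(p)=\frac1\pi\int_F\frac{|(z-p)^\perp|^2}{|z-p|^4}+\frac1{2\pi}\int_L\frac{\mathbf f\cdot p}{|z-p|^2}\ \ge\ -\frac12 . \tag{2.4}$$

**Lemma 2.1.** *A compact wet $\Gamma$-minimal set $K$ is Ahlfors regular at small scales. If $z_j\in K$ and $r_j\to0$, then $(K-z_j)/r_j$ subconverges, also locally in Hausdorff distance, to a wet minimal set for the limiting boundary. Global sets with bounded $\theta(\infty)$ have the same compactness property.*

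*Proof.* Consider a short arc at distance $d$ from $p$, with arclength $s$ measured from the nearest point. On it $|\mathbf f\cdot(z-p)|\le d+C|s|^{1+\alpha}$. So it contributes at most $\pi/2+o(1)$ to the last term of (2.3) as $R\to0$. This gives the upper area bound.

It also gives $\theta_K(p,R)\ge1/3$ for small balls that meet at most one edge, first for $p\in K\setminus\Gamma$ and then for all $p\in K$. Since $K$ is wet, every small ball centred on $K$ contains such a ball of comparable radius.

By these bounds and (F1), the rescaled sets $E_j$ converge to a wet set $E$, with no concentration of area on the boundary.

To prove minimality, let $\phi$ be an admissible map for $E$, supported in a ball $S$. Choose a compact set $R\subset E\cap S$ of smooth interior points with $|E\cap S\setminus R|<\varepsilon$. Cutting off the nearest-point projection gives a map $\psi$ that sends a neighbourhood of $R$ into $E$. It has a universal Lipschitz constant, and it is the identity outside a slightly larger neighbourhood. The area swept by the boundary of $E_j$ under $\phi$ tends to zero. Hence
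$$|E_j\cap S|\le|\phi\psi(E_j\cap S)|+o(1)\le|\phi(E\cap S)|+C_\phi\varepsilon+o(1).$$
The proof for global sets is the same. ∎

**Lemma 2.2.** *Let $K$ be compact, of finite area, and Almgren minimal off a wire $\Gamma$. Given a graph $\mathcal G$ and $\varepsilon>0$, there are a neighbourhood $U$ of $K\cup\mathcal G$ and a Lipschitz map $g$ fixing $\mathcal G$ such that $|g-\mathrm{id}|\le\varepsilon$ on $U$ and $|g(U)\setminus K|\le\varepsilon$.*

*Proof.* Choose $R$ and $\psi$ as above, with $|K\setminus R|<\varepsilon'$ and $|\psi-\mathrm{id}|<\varepsilon'$. Let $\pi$ be a Federer–Fleming projection of $K\cup\mathcal G$ to the $2$-skeleton of a grid of side $s$. Choose its centres so that the parametrized length of $\pi|_{\mathcal G}$ is bounded independently of $s$. The map $\pi$ sends a neighbourhood $U$ of $K\cup\mathcal G$ into the $2$-faces of the cubes that meet this set.

For small $s$, the cubes near $R$ are sent into $K$ by $\psi$. There are $O(1/s)$ cubes within distance $O(s)$ of $\Gamma\cup\mathcal G$. By the interior lower area bound, at most $C\varepsilon'/s^2$ cubes remain. Thus $|\psi\pi(U)\setminus K|\le C\varepsilon'+O(s)$. Finally apply (2.1); the swept set has area $O(s)+O(\varepsilon')$. ∎

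**Lemma 2.3.** *Let $E_j$ be a minimizing sequence in a class of compact sets with infimum $m<\infty$. Suppose the class is stable under Lipschitz maps fixing a wire $\Gamma$. Then a subsequence converges to a compact $\Gamma$-minimal set $K$ with $|K|=m$. For each neighbourhood $U$ of $K\cup\Gamma$ and large $j$, some Lipschitz map fixing $\Gamma$ sends $E_j$ into the union of $U$ and finitely many segments.*

*Proof.* Apply (F1) in $\mathbb R^n\setminus\Gamma$, and let $K$ be the closure of the limit. Projection onto a large ball $B_R$ shows that $|E_j\setminus B_{2R}|\to0$. Comparison with $\pi_s(E_j)$ gives
$$|E_j\cap U_s(\Gamma)|\le C|E_j\cap U_{2s}(\Gamma)\setminus U_s(\Gamma)|+o(1).$$
So no area is lost at infinity or on $\Gamma$, and $|K|=m$.

The area of $E_j$ outside any neighbourhood of $K\cup\Gamma$ tends to zero. A Federer–Fleming projection in a fixed fine grid, supported away from $K\cup\Gamma$, therefore sends $E_j$ into the union of $U$ and the $1$-skeleton. Follow it by the map of Lemma 2.2 and then by any Lipschitz $\phi$ fixing $\Gamma$. This gives $|K|=m\le|\phi(K)|$, which implies minimality. ∎

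## 3. Global sets of density at most 3/2

In this section we write $z=te+y$ with $y\perp e$, and $\rho=|y|$.

**Lemma 3.1.** *(a) A wet minimal cone whose boundary is a union of rays agrees, in a conical neighbourhood of each ray, with a book of one, two or three pages. The angles between its pages are at least $120^\circ$.*

*(b) A global set that is a cone of density less than $3/2$ is a book. If its density is $3/2$, it is either a $\mathbf Y$, or the union of a page and a plane that meets the page only at $0$.*

*Proof.* (a) A tangent cone at a point of the ray is invariant along the ray, so it is a book. Two pages at an angle less than $120^\circ$ could be pinched together with a gain of area. Vertices of the link cannot accumulate at the ray, since blowing up would then give a book with a singular point off its spine. So near the ray the link consists of finitely many radial arcs.

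(b) Let $\mathcal N$ be the link. Suppose that a hyperplane $\{\lambda=0\}$ avoids $\pm e$ and the vertices, and meets $\mathcal N$ transversally in at most two points $a,b$. (If there is one point, take $b=a$.) We claim that $\mathcal N$ is a union of meridians.

Centrally project either open hemisphere to an affine space. The net becomes a network of segments and at most two rays, balanced at every vertex other than the pole. If an affine function attains a minimum on a component, and does not attain it at the pole, then it is constant on that component. Consequently the component containing the pole has at least one ray, and any other component has at least two. So there is only one component.

Let $\mu$ be linear, with $\mu(e)=0$ and $\mu(a),\mu(b)\ge0$. The same principle, applied to $\mu/|\lambda|$, gives $\mu\ge0$ on $\mathcal N$. If also $\mu(a)=0$, then $\mu$ vanishes on the component of $\mathcal N\setminus\{\pm e\}$ through $a$. The common kernel of these $\mu$ is $\operatorname{span}(e,a)$, so that component is a meridian. The same holds for $b$. Any further component would have no ray, which is impossible. This proves the claim.

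So if the cone is not a book, almost every hyperplane meets $\mathcal N$ at least three times. By Crofton's formula the density is at least $3/2$. If it equals $3/2$, almost every hyperplane meets $\mathcal N$ exactly three times.

In that case, suppose $p\ne\pm e$ is a triple vertex. Moving a generic hyperplane across $p$ changes the parity of the count unless $-p$ is a triple vertex too. By homogeneity, $\mathbf f$ is constant on each half of $L$. Testing (2.2) with $\chi(|z|)Az$, for $A$ antisymmetric, shows that the two constants agree. Replacing $p$ by $-p$ if necessary, we have $\mathbf f\cdot p\ge0$.

Now (2.4) gives $\mathbf f\cdot p=0$ and $p^\perp=0$ almost everywhere. Testing (2.2) with $\chi p$ shows that the cone is invariant in the direction $p$. It is therefore a Y-cone with spine $\mathbb Rp$, which cannot contain $L$. So no such $p$ exists, and $\mathcal N$ is a meridian together with a disjoint great circle. ∎

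A *model* is a set of one of the following three kinds:

- a book as in Lemma 3.1(a);
- a translate $\mathbf Y+q\neq\mathbf Y$ that contains $L$;
- a *truncated Y*, obtained from such a translate by deleting the open half-plane beyond $L$.

**Lemma 3.2.** *A global set $F$ with $\theta_F(\infty)\le1$ is a model.*

*Proof.* Suppose some $p\notin L$ has density at least $3/2$. Then equality holds in (2.4), so $\mathbf f$ is the constant unit vector normal to $L$ that points away from $p$. Adding the half-plane $L+\mathbb R_+\mathbf f$ to $F$ gives a stationary varifold of density $3/2$ both at $p$ and at infinity. It is a cone about $p$ and agrees with $F$ near $p$, so it is a Y-cone. Thus $F$ is a truncated Y.

Otherwise $F\setminus L$ is smooth. By Lemma 3.1, the densities on $L$ and at infinity lie in $\{1/2,1\}$. If the density at some point of $L$ equals $\theta_F(\infty)$, then $F$ is a cone, hence a book.

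In the remaining case, all points of $L$ have density $1/2$ and $\theta_F(\infty)=1$. Take a regular value $t_0$ of $t$ on $F\setminus L$. For small $\varepsilon$ and large $R$, (F2) shows that $F\cap\{t=t_0,\ \varepsilon\le\rho\le R\}$ is a compact $1$-manifold with exactly three boundary points. This is impossible. ∎

**Lemma 3.3.** *Let $u$ define a minimal graph over $\{|t-t_0|\le R,\ a\le r\le R\}$, where $a\geq0$. Suppose that $|\nabla u|\le1/10$ and $|u|\le M$, and that $|u|\le\varepsilon$ on $\{r=a\}$. Then $|u(t_0,r)|\le\varepsilon+3Mr/R$.*

*Proof.* The coordinate functions are harmonic on the graph. Hence $3r/R-2r^2/R^2+(t-t_0)^2/R^2$ is superharmonic there. It is nonnegative, and it is at least $1$ on the other three sides. Apply the maximum principle. ∎

**Lemma 3.4.** *Let $F$ be a global set at finite Hausdorff distance from $\mathbf Y$. Then either $F=\mathbf Y$, or some limit of translates $F-t_je$ is a model $\mathbf Y+q\ne\mathbf Y$.*

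*Proof.* Let $v_1,v_2,v_3$ be the unit directions of the pages, so that $\sum v_i=0$. By (F1) and (F2), $\theta_F(\infty)=3/2$. Moreover, $F$ consists of a core at bounded distance from $L$ and three sheets
$$y=rv_i+u_i(t,r),\qquad r\ge A,$$
with $u_i\perp v_i$ and $|u_i|+r|\nabla u_i|\le C$. Take $A$ so large that $|\nabla u_i|\le1/10$.

*Step 1: each slice $F_t$ connects the three sheets.* Suppose this fails at $t=0$. Then, for some $\eta>0$, the slab $F\cap\{|t|\le\eta\}$ splits into two sets $F',F''$ at positive distance, each containing at least one sheet. Label them so that $F'$ misses $L$.

Define $p:F\to\mathbf Y$ by $p=te+(r-A)v_i$ on sheet $i$ and $p=te$ on the core. For large $R$, choose a bi-Lipschitz map $\sigma$ of $\mathbf Y$ that changes only $t$, is supported in $B_R$, and stretches $\{|t|\le\eta/2\}$ over $\mathbf Y\cap B_{R/2}$. The union of the one or two pages belonging to $F'$ is not stationary. So a deformation $\phi$ supported in $B_{R/2}$ lowers its area by $cR^2$.

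Use $\phi\sigma p$ on $F'$ and $\sigma p$ on the rest of $F$, and interpolate with the identity in $B_{2R+1}\setminus B_{2R}$. The resulting Lipschitz map sends $L$ into $L$, so it sweeps no area. It lowers the area of $F$ by $cR^2-o(R^2)$, a contradiction.

Put $b(y)=\max_i y\cdot v_i$. For large $s$, the set $F_t\cap\{b\le s\}$ joins three points $a_i$ with $a_i\cdot v_i=s$. Hence
$$\mathcal H^1(F_t\cap\{b\le s\})\ge\min_q\sum_i|a_i-q|\ge\sum_i a_i\cdot v_i=3s. \tag{3.1}$$

*Step 2: a tilt estimate.* Let $\chi_0$ be a cutoff supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\zeta_0$ decrease from $1$ on $(-\infty,1]$ to $0$ on $[2,\infty)$. Put $\chi=\chi_0(t/R)$ and $\zeta=\zeta_0(b/R)$. Test (2.2) with $\chi^2\zeta y$, which vanishes on $L$. We have
$$\operatorname{div}_Fy=1+|e^\perp|^2,\qquad e^T\cdot y=-e^\perp\cdot y^\perp,$$
and $v_i^T\cdot y=r-v_i^\perp\cdot y^\perp$ on sheet $i$.

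On the sheets, $|y^\perp|\le|u_i|+r|\nabla u_i|$ and the area element is $1+O(|\nabla u_i|^2)$. On the core, $|y|\le C$, and the part with $|t|\le2R$ has area $O(R)$. Absorb the term containing $\chi'$ by the Cauchy–Schwarz inequality, and integrate the term containing $\zeta'$ by parts in $r$. This gives
$$\int_F\chi^2\zeta\Big(1+\frac{|e^\perp|^2}2\Big)\le3\iint_{r>0}\chi^2\zeta_0(r/R)\,dt\,dr+C\mathcal E_R,$$
where
$$\mathcal E_R=\frac1R+\frac1{R^2}\sum_i\iint_{|t|\le2R,\ A\le r\le2R}\big(|u_i|+r|\nabla u_i|\big)^2 .$$
By (3.1) and the coarea formula, $\int_F\chi^2\zeta$ is at least the first term on the right. Therefore
$$\int_{F\cap B_R}|e^\perp|^2\le C\mathcal E_R\le C. \tag{3.2}$$

*Step 3: conclusion.* Let $F_\infty$ be a limit of $F-t_je$ with $|t_j|\to\infty$. By (3.2) it satisfies $e^\perp=0$, so by (2.2) it is invariant along $L$. Its force is then constant, and this constant is zero because the blow-down is $\mathbf Y$. By Step 1, applied to $F_\infty$, its slice has a branch point. The density there is at least $3/2$. Monotonicity now gives $F_\infty=\mathbf Y+q$.

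Suppose that all these limits equal $\mathbf Y$. Then $u_i(t,A)\to0$ as $|t|\to\infty$. By Lemma 3.3, each limit of $u_i(R\,\cdot)$ as $R\to\infty$ is a bounded harmonic function on the half-plane that vanishes on the boundary away from $0$. So it is zero. Dominated convergence gives $\mathcal E_R\to0$. By (3.2), $F$ is invariant along $L$, and hence $F=\mathbf Y$. ∎

## 4. The film near the wire

In §§4–6, $K$ is a compact wet $\Gamma$-minimal set, $X=K\cup\Gamma$, and $0\in K$. Parametrize the branches of $\Gamma$ at $0$, if there are any, as $\gamma_a(t)$ with $|\gamma_a(t)|=t$. Let $e_a$ be their initial directions. Near a branch $\gamma$ we use the functions
$$t(z)=|z|,\qquad\rho(z)=|z-\gamma(|z|)|.$$
Under blow-up about points of $\gamma$ tending to $0$, at scales $o(t)$, they converge to the functions $t,\rho$ of §3. The convergence is $C^1$ away from $L$.

Let $r_j\to0$ and $E_j=K/r_j\to\mathbf C$. Fix $\delta>0$ so small that the conical neighbourhoods of angle $4\delta$ about the rays are disjoint and $\mathbf C$ is a book in each. A *horn* is a region $\{\rho\le\delta t\}$. In this section we work in $E_j$, for large $j$ and $1/8\le t\le8$. Let $k$ be the number of pages of $\mathbf C$ in the horn under consideration.

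By monotonicity, every limit of $E_j$ at scales tending to zero, about points of this branch, is a global set with $\theta(\infty)\le k/2$. By (2.4), its densities off $L$ are at most $2$.

Fix $\varepsilon_0<1/100$ so small that an Almgren minimal cone of density at most $2$ with $|e^\perp|\le\varepsilon_0$ is a plane or a Y-cone. This is possible by compactness and the density gap $\eta_0$.

Consider a point of the film that lies in the horn and off the wire. We call it *straight* if it is regular and its tangent cone is an orthogonal product $\mathbb R\xi\times M$ such that:

- $\xi$ is a unit vector with $|\xi-\nabla t|<\varepsilon_0$;
- the derivative of $\rho$ is less than $-1/4$ along one unit ray of $M$, and greater than $1/4$ along the other one or two.

Otherwise we call it *bad*.

Straightness is an open condition under the convergence in (F2). It holds on $\mathbf C$ in the horn, so the supremum of $\rho$ over bad points tends to zero. It also holds on every model, off $L$. Hence:

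**(∗)** If $w_j$ is bad, and we rescale by $\rho(w_j)$ about a point of the wire within $O(\rho(w_j))$ of $w_j$, then no limit is a model.

The *shadow* of a bad point $w$ is the interval $(t(w)-\rho(w),\,t(w)+\rho(w))$. A *gap* is a component of the union of the shadows. A value of $t$ that lies in no gap is *clear*. For an interval $I$, $|I|$ denotes its length. A bad point over a gap $I$ satisfies
$$\rho\le\operatorname{dist}(t,\partial I). \tag{4.1}$$

The next lemma is the main analytic step. It rules out long chains of bad points.

**Lemma 4.1.** *Suppose $z_j$ lies on the wire, $s_j\to0$, and $(E_j-z_j)/s_j\to\mathbf Y$. Along a subsequence there are points $z_j'$ of the wire, with $|z_j'-z_j|=o(s_j)$, such that $t(z'_j)$ lies in the shadow of no bad point with $\rho\le s_j$.*

*Proof.* Normalize so that $z_j=0$, $s_j=1$, and $L$ is tangent to the wire at $0$. Consider three-page books $\mathbf B$ whose angles are at least $100^\circ$. Let $\omega_j(s)$ be the least $h$ such that, for some such book, each of the two sets, film and book, lies within $hs$ of the other inside $B_s$. A minimal limit of such books is a $\mathbf Y$.

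Choose $h_j\to0$ so slowly that the slope of the wire in $B_1$ is $o(h_j)$ and
$$\sigma_j:=\inf\{\sigma>0:\ \omega_j\le h_j\text{ on }[\sigma,1]\}\longrightarrow0 .$$
If $\sigma_j=0$ along a subsequence, then (∗) shows that $z_j'=0$ works.

Otherwise rescale once more so that $\sigma_j=\lambda$, where $\lambda$ is a small universal constant fixed below. In $B_1$ the film is now $h_j$-close to a book $\mathbf B_j$, and $\mathbf B_j\to\mathbf Y$. Consider all limits at scale $h_j$ about points of the wire in $B_{1/2}$. They are global sets within distance $1$ of $\mathbf Y$.

Suppose they all equal $\mathbf Y$. Outside a tube of radius $Ah_j$, the film consists of three minimal graphs over the pages of $\mathbf B_j$, with $|u|\le h_j$ and small slope. Inside the tube of radius $2Ah_j$, it is $o(h_j)$-close to $\mathbf B_j$. Lemma 3.3 gives
$$|u(t,r)|\le o(h_j)+Ch_jr\qquad\text{for }|t|\le1/4,\ r\le1/8 .$$
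So $u/h_j$ converges uniformly to a bounded harmonic function that vanishes on $\{r=0\}$. By odd reflection, the limit on page $i$ is $rc_i+O(t^2+r^2)$, with universal bounds.

Tilt page $i$ by $h_jc_i$. The new book shows that $\omega_j(s)\le(C\lambda+o(1))h_j$ for $\lambda/2\le s\le\lambda$. If $C\lambda<1$, this contradicts the definition of $\sigma_j$.

So some limit differs from $\mathbf Y$. By Lemma 3.4 and a diagonal argument, there are points $z'_j\in B_{2/3}$ on the wire about which the limit at scale $h_j$ is $\mathbf Y+q\ne\mathbf Y$. This set has density $1$ at the origin.

Now consider a limit about $z_j'$ at any scale $\rho_j$ no larger than the original scale $s_j$.

- If $\rho_j/h_j\to\infty$, the limit is a $\mathbf Y$, by the definition of $\sigma_j$ and the hypothesis.
- If $\rho_j$ is comparable to $h_j$, the limit is a dilate of $\mathbf Y+q$.
- If $\rho_j/h_j\to0$, the limit has $\theta(\infty)\le1$, and Lemma 3.2 applies.

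In each case the limit is a model, so (∗) gives the conclusion. ∎

**Proposition 4.2.** *If $k\le2$, there are no bad points for large $j$. If $k=3$, the gaps meeting $[1/4,4]$ have the following properties.*

*(a) Their lengths tend to zero uniformly.*

*(b) There is $c>0$ such that, for large $j$, every bad point over such a gap $I$ has $\rho\ge c|I|$.*

*Proof.* The first assertion follows from Lemma 3.2 and (∗).

If (a) fails, centre at the midpoints of intervals of fixed length contained in gaps. Apply Lemma 4.1 at a scale $s_j\to0$ that decreases slowly and exceeds $\rho$ at every bad point. This produces a clear value in a gap, a contradiction.

If (b) fails, take bad points $w_j$ over gaps $I_j$ with $\rho(w_j)=o(|I_j|)$. Rescale by $|I_j|$ about $\gamma(t(w_j))$, and let $F$ be the limit. If $\theta_F(0)\le1$, then the limit at scale $\rho(w_j)$ is a model, contrary to (∗). So, by Lemma 3.1, $\theta_F(0)=3/2=\theta_F(\infty)$, and $F$ is a cone.

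If $F=\mathbf Y$, then Lemma 4.1 and (4.1) give a clear value near the midpoint of $I_j$, a contradiction.

Otherwise $F$ contains a plane that meets the rest of $F$ only at $0$. Let $w$ maximize $t$ on the unit circle of this plane. The differential of $(t,\rho)$ on the plane is degenerate along $\mathbb Rw\setminus\{0\}$. So every point of this punctured line is a limit of bad points. The shadows of these limit points cover $\mathbb R\setminus\{0\}$. But one endpoint of $I_j$ has a nonzero limit, and endpoints of gaps are clear. This is again a contradiction. ∎

### Pages

At a straight point, $(t,\rho)$ is a uniformly bi-Lipschitz coordinate system on each sheet. A triple curve is a graph over $t$, with one sheet below it and two above. So, within the straight part, each point has a unique *descent*: a path on which $t$ is constant and $\rho$ decreases. Descents depend continuously on their starting points. Ascents also exist, although they need not be unique.

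Every point of the film over
$$\Omega=\{(t,\rho):\ \operatorname{dist}(t,\text{clear values})<\rho\le\delta t\}$$
is straight. The top $\{\rho=\delta t\}$ consists of $k$ arcs. Descending from them defines sections $\psi_1,\dots,\psi_k$ of $(t,\rho)$, whose images cover the film over $\Omega$. Once two descents meet, they agree from then on.

The domain $\Omega$ is Lipschitz, so the maps $\psi_i$ are uniformly Lipschitz. They remain so when extended by $\psi_i(t,0)=\gamma(t)$.

### Cuts

Call $t_0$ *admissible* if, for some $c'>0$, no bad point satisfies $|t-t_0|<c'\rho$. Clear values are admissible. By (4.1) and Proposition 4.2(b), so are the values in a gap $I$ within $c|I|$ of its ends. Thus the admissible values in $[1,2]$ have measure bounded below independently of $j$.

Fix a smooth partition of unity $\chi_a$ on the sphere, with $\chi_a=1$ on the cap of radius $2\delta$ about $e_a$. Given an admissible value $t_a$ for each horn, define the *cut*
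$$D=\Big\{|z|<\sum_at_a\chi_a(z/|z|)\Big\}.$$
If there are no horns, a cut is a ball. Let $N$ be the intersection of the film with $\partial D$, and let $N^*$ be the union of $N$ and the part of the wire in $D$.

Outside the horns, the film is $C^1$-close to $\mathbf C$ and transverse to $\partial D$. In a horn, $N$ is a tree formed by at most three descents. Two descents that stay distinct down to the wire remain at distance at least $c\rho$ from each other near it. Otherwise a blow-up at their endpoint, together with (F2), would show that they merge. So $N^*$ is a graph. Returning to the scale of $K$, we also have
$$\operatorname{dist}(w,N)\le C_D\operatorname{dist}(w,\partial D)\qquad(w\in X). \tag{4.2}$$
To see this in a horn, move along the sheets at constant $\rho$ if $|t-t_a|<c'\rho/2$, and otherwise move to $\gamma_a(t_a)$.

**Lemma 4.3.** *Suppose the inclusion of $N^*$ extends to a Lipschitz map from the abstract cone over $N^*$ into a set $S$. Then there is a Lipschitz map $R_D$ of $\mathbb R^n$ that fixes $\Gamma\cup(X\setminus D)$ and sends $\bar D$ into $S$. In particular $|K\cap D|\le|S|$.*

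*Proof.* The abstract cone is a finite contractible polyhedron, hence an absolute Lipschitz retract. So the identity of $N^*$ extends to a Lipschitz map from $\bar D$ to this cone. Compose with the given map, and use the identity on $X\setminus D$. The result is Lipschitz by (4.2). ∎

## 5. Uniqueness of the tangent cone

We need the horns to be the same at all scales. David [D3] proves uniqueness of tangent cones under a "full length" hypothesis on the cone. Here no such hypothesis is required.

**Theorem 5.1.** *A compact wet $\Gamma$-minimal set has a unique tangent cone at each of its points.*

We use the nonsmooth Łojasiewicz inequality [BDL, Theorem 3.1]. If $\mathcal L$ is continuous and subanalytic near $v_\infty$, there is $\vartheta\in(1/2,1)$ such that
$$|\mathcal L(v)-\mathcal L(v_\infty)|^\vartheta\le C|\xi| \tag{5.1}$$
for all $v$ near $v_\infty$ and all subgradients $\xi$ at $v$. (This is trivial if $v_\infty$ is not critical.)

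*Proof.* Put
$$M(r)=r^\alpha+\int_{K\cap B_r}\frac{|z^\perp|^2}{|z|^4}.$$
We claim that there is $\kappa\in(1/2,1)$ such that, for small $r$,
$$M(r)\le C\big(M(2r)-M(r)\big)^\kappa . \tag{5.2}$$
It suffices to prove such an inequality along some subsequence of any sequence $r_j\to0$, with constants depending on the subsequence. So let $E_j=K/r_j\to\mathbf C$ and $d=M(2r_j)-M(r_j)$. Note that $r_j^\alpha=O(d)$.

*Choice of a cut.* The admissible tuples $(t_a)$ with entries in $[1,2]$ have measure bounded below. Apply the coarea formula to each homothetic family of cuts, and then Fubini's theorem. This gives a cut with $B_1\subset D\subset B_2$ and
$$\int_N|z^\perp|^2=O(d),$$
for which (2.2) holds on $D$ with the usual boundary term.

Let $\tau$ be the unit tangent of $N$ and $\nu$ its outer conormal. Then $z\cdot\nu\ge0$, $|z\wedge\tau|\ge c$, and $|z\wedge\tau|^2=(z\cdot\nu)^2+|z^\perp|^2$. Testing with the field $z$ gives
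$$|E_j\cap D|=\frac12\int_N|z\wedge\tau|+O(d). \tag{5.3}$$

Let $\omega=z/|z|$ on $N$, and let $\ell$ be its length. Let $\ell_0=2\pi\theta_K(0)$ be the length of the link of $\mathbf C$. Testing with $z/\max(1,|z|^2)$ and using (2.3) gives
$$\ell\ge\int_N\frac{z\cdot\nu}{|z|^2}\ge2|E_j\cap B_1|-O(d)\ge\ell_0+2M(r_j)-O(d). \tag{5.4}$$

*A shorter net.* Subdivide $N$ so that its points on the wire are vertices and $\omega$ has length at most $\lambda$ on each edge. Along a subsequence, the abstract graph is fixed. By §4, we may assume that the edges converge to geodesic arcs, possibly degenerate, that tile the link of $\mathbf C$.

For a placement $v$ of the vertices on the sphere, with the wire vertices pinned at the points $e_a$, let $\mathcal L(v)$ be the length of the corresponding geodesic net. This function is Lipschitz and subanalytic. Now let $v$ be the placement given by $\omega$, after moving the wire vertices by $O(d)$ to the $e_a$. Then $v\to v_\infty$ and $\mathcal L(v_\infty)=\ell_0$.

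For a large constant $A$, let $v'$ minimize $\mathcal L(v')+A|v'-v|^2$. Put
$$g_1=\ell-\mathcal L(v)\ge-O(d),\qquad g_2=\mathcal L(v)-\mathcal L(v')\ge A|v-v'|^2 .$$
We have $|v'-v|\le C/A$, so (5.1) applies at $v'$. There $\mathcal L$ has a subgradient of norm at most $2A|v-v'|$. Hence, with $\kappa=1/(2\vartheta)$,
$$\ell-\ell_0\le g_1+g_2+Cg_2^{\kappa}. \tag{5.5}$$

Let $\sigma$ be the geodesic net with vertices $v'$. Parametrize each edge of $\omega$ and of $\sigma$ on $[0,1]$ with constant speed. Suppose an edge of $\omega$ has length $l$, and the geodesic $\omega_0$ with the same endpoints has length $l_0$. Integration by parts gives
$$l^2-l_0^2=\int_0^1|\omega'-\omega_0'|^2-l_0^2|\omega-\omega_0|^2\ \ge\ \sup|\omega-\omega_0|^2$$
for small $\lambda$. Therefore, with $C$ universal,
$$\sup|\omega-\sigma|^2\le C\lambda g_1+Cg_2/A+O(d).$$

*The competitor.* For $0\le s\le1$ put $\Phi(s,\cdot)=s\,(s\omega+(1-s)\sigma)$. Then $|\partial_s\Phi|\le1+|\omega-\sigma|^2$. If $\lambda$ is small and $A$ is large, the area of $\Phi$ is at most
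$$\big(1+\sup|\omega-\sigma|^2\big)\Big(\frac\ell2-\frac{g_1+g_2}6\Big)\le\frac\ell2-\frac{g_1+g_2}{12}+O(d).$$

Join $N$ to $\omega(N)$ by radial segments. These have area $\frac12\int_N|z\wedge\tau|-\ell/2$. Join each branch of the wire to the track of its vertex by a straight homotopy, which has area $O(d)$. Lemma 4.3 and (5.3) now give $g_1+g_2\le O(d)$. Together with (5.4) and (5.5), this proves (5.2).

*Conclusion.* Let $M_i=M(2^{-i})$ and $d_i=M_{i-1}-M_i$. By (5.2), $M_{i-1}\le Cd_i^\kappa$. With $\epsilon=1-1/(2\kappa)>0$, it follows that
$$d_i^{1/2}\le Cd_iM_{i-1}^{\epsilon-1}\le C(M_{i-1}^\epsilon-M_i^\epsilon).$$
So $\sum d_i^{1/2}<\infty$, and by Cauchy–Schwarz $|z^\perp|/|z|^3$ is integrable on $K$ near $0$. For $\chi\in C^1_c(\mathbb R^n)$, testing (2.2) with $\chi(z/r)z$ gives
$$\frac d{dr}\Big(r^{-2}\int_K\chi(z/r)\Big)=-r^{-4}\int_K\nabla\chi(z/r)\cdot z^\perp+O(r^{\alpha-1}).$$
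The right side is integrable near $r=0$. Hence $K/r$ converges. ∎

From now on $\mathbf C$ is the tangent cone at $0$. Horns, gaps and pages are defined for all small $t>0$. Since Proposition 4.2 applies to every sequence $r_j\to0$, gaps have length $o(t)$ and the constant in (b) is uniform near $0$.

## 6. Blocks have finitely many types

A *$\Lambda$-complex* is a CW complex $Q$ of dimension at most two, with a map $q:Q\to\mathbb R^n$, such that:

- $Q$ has at most $\Lambda$ cells;
- each $2$-cell is attached by a monotone parametrization of a loop of at most $\Lambda$ edges;
- $q$ is injective on each open cell, and its composition with each characteristic map is $\Lambda$-Lipschitz.

For subsets of $\mathbb R^n$, $q$ is the inclusion. Gluing boundedly many such complexes along subgraphs, after subdividing edges, increases $\Lambda$ by a bounded amount.

There are finitely many combinatorial types of $\Lambda$-complexes. Two Lipschitz monotone parametrizations of a loop can be joined by interpolating linearly in arclength. These two facts give:

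**(∗∗)** If a loop of at most $2\Lambda$ edges is null-homotopic in $Q$, then any $\Lambda'$-Lipschitz monotone parametrization of its image extends to a $C(\Lambda,\Lambda')$-Lipschitz map of the disc into $q(Q)$.

We use two sources of complexes with bounded $\Lambda$.

*Regular pieces.* Suppose $E_j\to E$, and $E$ is regular on a compact domain whose piecewise smooth boundary is transverse to $E$. By (F2), the parts of $E_j$ in this domain, or in domains converging to it in $C^1$, are uniformly bi-Lipschitz to one finite polyhedron.

*Necks.* There is $\eta\in(0,\eta_0/2)$ with the following property. Suppose $E$ is Almgren minimal in $B(w,2R)$, that $0\le4r\le R\le1$, and that $\theta_E(w,s)$ lies in $[1,3]$ and varies by at most $2\eta$ for $r/2<s\le2R$. Then $E\cap\{r\le|z-w|\le R\}$ is a complex with bounded $\Lambda$.

Indeed, by compactness and (F2), each dyadic piece is the image of a conical annulus under a uniformly bi-Lipschitz map that preserves $|z-w|$. By interpolation across each piece, we can arrange that every edge or circle has constant speed on the two boundary spheres. The parametrizations then fit together with no loss in their Lipschitz constants. The case $r=0$ also shows that nonregular points are isolated.

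**Lemma 6.1.** *Let $E_j\to E$ be Almgren minimal near $z\in E$, with $\theta_E(z)\le2$. For each small $r$ there are a subsequence, points $z_j\to z$ and a constant $\Lambda$ such that $E_j\cap\bar B(z_j,r)$ is a $\Lambda$-complex whose $1$-skeleton contains $E_j\cap\partial B(z_j,r)$.*

*Proof.* We use induction on $\Theta=\theta_E(z)$, in steps of $\eta$. The case of a regular point is clear, so assume $\Theta\ge3/2+\eta_0$. Take $r$ so small that $\theta_E(z,3r)<\Theta+\eta$ and $z$ is the only nonregular point in $B(z,3r)$. Put
$$\sigma_j(w)=\inf\{s\in(0,r]:\ \theta_{E_j}(w,s)>\Theta-\eta\},\qquad m_j=\inf_{\bar B(z,r)}\sigma_j .$$
Then $m_j\to0$, and $\sigma_j(w_j)\to0$ forces $w_j\to z$.

If $m_j=0$, upper semicontinuity gives a point $z_j$ of density at least $\Theta-\eta$. The whole ball about it is then a neck.

Otherwise choose $z_j$ with $\sigma_j(z_j)\le2m_j$. The annulus between radii $8m_j$ and $r$ is a neck. The sets $(E_j-z_j)/m_j$ subconverge to a set whose densities are all at most $\Theta-\eta$. This set is regular near $\partial B_8$ and transverse to it. Apply the induction hypothesis at its finitely many nonregular points in $B_8$. What remains is a regular piece. ∎

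For a gap $I$ and a height $H_I\in(|I|,2|I|)$, define the *block*
$$K_I=K\cap\{t\in\bar I,\ \rho\le H_I\}.$$
It contains four paths with the same endpoints. The path $\beta_0$ is the wire. For $i=1,2,3$, the path $\beta_i$ is the image under $\psi_i$ of the other three sides of the *box* $\bar I\times[0,H_I]$.

**Proposition 6.2.** *One can choose the heights and a constant $\Lambda$ so that the following holds for every gap near $0$, after rescaling by $|I|$. There are a $\Lambda$-complex $q:Q_I\to K_I$ and edge paths $\hat\beta_0,\dots,\hat\beta_3$ in $Q_I$, with common endpoints and at most $\Lambda$ edges each, such that $q\hat\beta_i=\beta_i$. There is also a continuous map $c:K_I\to Q_I$ with $c\beta_i\simeq\hat\beta_i$ relative to endpoints.*

*Proof.* It suffices to prove this along a subsequence of any sequence of gaps tending to $0$. Rescale by their lengths and let $F$ be the limit.

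Take $1<H<2$, and take $\sigma>0$ smaller than the constant in Proposition 4.2(b). The boundary of the region $\{t\in\bar I,\ \sigma\le\rho\le H\}$ has a fixed neighbourhood free of bad points. By the choice of $\varepsilon_0$, $F$ is regular there and satisfies the non-strict straightness inequalities. By Sard's theorem on the triple curves, we can choose $\sigma$ and $H$ so that this boundary is transverse to $F$.

Apply Lemma 6.1 at the finitely many nonregular points of the region. The rest is a regular piece. So $K_I\cap\{\rho\ge\sigma\}$ is a complex with bounded $\Lambda$.

Form $Q_I$ by attaching the mapping cylinder of $t:K_I\cap\{\rho=\sigma\}\to\bar I$. Define $q$ on the cylinder by descent, which is possible by Proposition 4.2(b). This adds boundedly many uniformly Lipschitz cells, and the paths $\beta_i$ lift to edge paths.

The cylinder is a finite contractible complex. So the identity on $K_I\cap\{\rho=\sigma\}$ and on the wire extends to a map from $K_I\cap\{\rho\le\sigma\}$ into the cylinder. Use the identity elsewhere to define $c$. Contractibility gives $c\beta_i\simeq\hat\beta_i$. ∎

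The *type* of a block is the combinatorial type of $(Q_I,\hat\beta_0,\dots,\hat\beta_3)$. There are finitely many types. A block is *trivial* if its four paths $\hat\beta_i$ are homotopic relative to endpoints.

### Maps between the film and its cone

From now on we use only small cuts $D$ at clear values $t_a=(1+o(1))r$. Put $Z=\mathbf C\cap\bar D$. Let $N_Z^*$ be the union of $\mathbf C\cap\partial D$ and the boundary rays in $D$. Near those rays, give the pages of $Z$ the coordinates $(t,\rho)$.

Patching dyadic pieces as for necks gives a Lipschitz homeomorphism $\Psi$ from $Z$ to $K\cap\bar D$ outside the horns. On $\partial D$ it is $o(r)$-close to the identity. Extend it by the maps $\psi_i$. We obtain a Lipschitz map
$$\Psi:\ Z\setminus\{\text{interiors of the boxes}\}\longrightarrow K\cap\bar D .$$
It is injective on each page. It restricts to a homotopy equivalence $N_Z^*\to N^*$, since it only folds initial segments of edges together.

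In the other direction, define $p:K\cap\bar D\to Z$ as follows. Outside the horns, $p=\Psi^{-1}$. In a horn, $p$ sends $\{\rho\le\delta t/2\}$ to the ray, preserving $t$. For $\rho\ge\delta t/2$ it sends $\psi_i(t,\rho)$ to the point $(t,2\rho-\delta t)$ of page $i$. On $N^*$, the map $p$ is a homotopy inverse of $\Psi$.

Let $\mathcal F$ be a finite set of gaps in $D$. Form a finite complex $Z_{\mathcal F}$ by replacing the segment of the ray over each $I\in\mathcal F$ with $Q_I$. Page $i$ is attached along $\hat\beta_i$, and the wire runs along $\hat\beta_0$. Then $p$ can be modified to a continuous map
$$p_{\mathcal F}:K\cap\bar D\to Z_{\mathcal F}$$
that takes wire to wire. To do this, retract $K\cap\{t\in\bar I,\ \rho\le\delta t/2\}$ onto $K_I$ by descent and apply $c$. The two end slices are trees. So, by homotopy extension, we may assume that they map to the two endpoints, that the three top arcs map to $\hat\beta_1,\hat\beta_2,\hat\beta_3$, and that the wire maps to $\hat\beta_0$.

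## 7. Proof of Theorem A

**Lemma 7.1.** *For each small cut $D$ there is a neighbourhood $U$ of $K\cap\bar D$ with the following property. Every integral cycle in $N^*$ that bounds in $U$ also bounds an integral current of bounded multiplicity in $K\cap\bar D$.*

*Proof.* For each horn, put into $\mathcal F$ one gap of each type that occurs in that horn within $D$. The map $p_{\mathcal F}$ extends to a neighbourhood $U$ of $K\cap\bar D$.

Write the given cycle as $\Psi_\#\zeta$, where $\zeta$ is a cycle in $N^*_Z$. Let $T_Z$ be the cone over $\zeta$. It has constant multiplicity on each face of $Z$. In a three-page horn, call the multiplicities of the pages $\mu_1,\mu_2,\mu_3$.

By hypothesis, $\zeta$ bounds a cellular chain in $Z_{\mathcal F}$. Each outer edge belongs to only one face, so this chain has the same face multiplicities as $T_Z$. Consequently
$$\sum_i\mu_i(\hat\beta_i-\hat\beta_0)$$
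bounds a cellular chain in $Q_I$, for each $I\in\mathcal F$. The same chain works for every gap of the same type in the same horn.

So, for every gap in $D$, the cycle $\sum_i\mu_i(\beta_i-\beta_0)$ bounds a current in $K_I$ with uniformly bounded multiplicity and mass at most $C|I|^2$. Remove the boxes from $T_Z$, push forward by $\Psi$, and add these currents with the appropriate signs. Since $\sum|I|<\infty$, the series converges in mass and in boundary mass. The result is the required current. ∎

*Proof of Theorem A.* We may assume $\Gamma=\operatorname{spt}\Sigma$. Let $s_0$ be the infimum of the size.

Following [DH], let $T_j$ minimize $\mathbf S+j^{-1}\mathbf M$ among fillings of $\Sigma$ in a large ball. It exists by Federer–Fleming compactness and the lower semicontinuity of size [M], [DH]. Projection onto the ball shows that it also minimizes among all fillings. Its associated varifold, with weight $1+j^{-1}|\text{multiplicity}|$, is stationary off $\Gamma$ and has density at least one. By monotonicity, $|\operatorname{spt}T_j|=\mathbf S(T_j)\to s_0$.

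Apply Lemma 2.3 to the class of compact sets that contain the support of a filling. We obtain a $\Gamma$-minimal set $K$ with $|K|=s_0$, such that $\Sigma$ bounds in every neighbourhood of $X=K\cup\Gamma$.

The set $K$ is wet. Otherwise some subarc of $\Gamma$ misses $K$. Collapsing its complement gives a map $X\to S^1$ that sends $\Sigma$ to a nonzero class, and this map extends to a neighbourhood of $X$. That is impossible. Thus $X=K$.

Cover $K$ by cuts $D_1,\dots,D_m$ as in Lemma 7.1, with various centres. Put $Y_l=K\setminus(D_1\cup\dots\cup D_l)$. We show by induction on $l$ that, for every $\varepsilon>0$, the cycle $\Sigma$ bounds an integral current supported in $K\cup U_\varepsilon(Y_l)$. This holds for $l=0$.

Let $D=D_l$. By (4.2), there is a Lipschitz map $\phi$ that fixes $K$ and retracts a neighbourhood of $N$ in $\partial D$ onto $N$. Take a filling $T$ in $K\cup U_{\varepsilon'}(Y_{l-1})$, with $\varepsilon'$ small.

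The current $\phi_\#(T\llcorner D)$ lies in the neighbourhood given by Lemma 7.1. Its boundary is an integral flat cycle in the graph $N^*$, hence a simplicial cycle by the constancy theorem. Lemma 7.1 gives an integral current $T'$ in $K\cap\bar D$ with the same boundary. Then
$$T'+\phi_\#\big(T\llcorner(\mathbb R^n\setminus D)\big)$$
has boundary $\Sigma$. It is supported in $K\cup U_\varepsilon(Y_l)$ if $\varepsilon'$ is small enough. This completes the induction.

Since $Y_m$ is empty, we obtain an integral filling supported in $K$. Its size is at most $|K|=s_0$. Repeating the $m$ replacements with $\phi=\mathrm{id}$ makes its multiplicity bounded. ∎

## 8. Proof of Theorem B

### Two algebraic lemmas

A subgroup $F\le G$ is *malnormal* if $gFg^{-1}\cap F=\{1\}$ for every $g\notin F$.

**Lemma 8.1.** *Let $G$ be obtained by amalgamating groups $G_1,\dots,G_k$ with a group $A$ along common subgroups $F_l\le A,\,G_l$. Suppose that $F_l$ is malnormal in $G_l$. Let $G^{(l)}$ be generated by $A$ and the $G_i$ with $i\ne l$. There are maps of sets $\pi_l:G\to G^{(l)}$ that fix $G^{(l)}$ and commute with inversion, such that $xyz=1$ implies*
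$$\pi_l(x)\pi_l(y)\pi_l(z)=1$$
*for all but at most one $l$.*

*Proof.* By malnormality, the two-sided action of $F_l\times F_l$ on $G_l\setminus F_l$ is free.

If a nontrivial double coset is its own inverse, it contains an involution. Indeed, $g^{-1}=fgf'$ implies $(gf)^2\in F_l$. This element commutes with $gf\notin F_l$, so it is trivial. We can therefore choose representatives $h$ of the nontrivial double cosets, forming a set closed under inversion. Put $\pi_l(fhf')=ff'$.

Extend $\pi_l$ letter by letter to reduced words in $G=G^{(l)}*_{F_l}G_l$, leaving the letters in $G^{(l)}$ unchanged. Two-sided equivariance makes this well defined, and it commutes with inversion.

In the Bass–Serre tree of this amalgam, let $o$ be the vertex of $G^{(l)}$. If $uo$ lies on the segment $[o,uvo]$, then $\pi_l(uv)=\pi_l(u)\pi_l(v)$. Suppose the median of $o,xo,xyo$ has the form $uo$. Then we can write $x=uv^{-1}$, $y=vw^{-1}$ and $z=wu^{-1}$, and $\pi_l$ respects these three products. The required identity follows.

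This tree is obtained by collapsing edges in the tree of the full amalgam, and collapsing preserves medians. So the identity can fail only when the median in the full tree is a vertex of type $G_l$. That happens for at most one $l$. ∎

**Lemma 8.2.** *Let $Q$ be a connected complex with $m\ge2$ pairwise nonhomotopic paths between two given points. Join three copies of $Q$ end to end, by two segments, to form a complex $S$. Let $\Theta$ be the graph with two vertices joined by $m$ edges, and map its $i$-th edge to the concatenation of the three $i$-th paths. Then $\pi_1\Theta\to\pi_1S$ is injective with malnormal image.*

*Proof.* In the universal cover of $S$, collapse each lift of each copy of $Q$ to a point. The result is a tree.

A reduced path in $\tilde\Theta$ maps to a path in this tree without backtracking. Indeed, it crosses each middle copy from one end to the other, and it turns in an end copy along a nontrivial loop. So each nontrivial element of $\pi_1\Theta$ acts by translation along the image of its axis. This gives injectivity.

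Since the $m$ paths are nonhomotopic, a crossing of a middle vertex of the tree determines the index $i$ and the lift of the $i$-th concatenated path. Suppose $g$ conjugates one nontrivial element of $\pi_1\Theta$ to another. Then $g$ takes one axis to the other. So it takes the image of an edge of $\tilde\Theta$ to the image of an edge with the same index. Some element of $\pi_1\Theta$ does the same. Deck transformations act freely, so that element is $g$. ∎

### Spanning

Choose a homotopy equivalence $h:(P,P_0)\to(P',P_0')$ to a finite simplicial pair of dimension at most two. By approximation, we may take $h$ Lipschitz and such that it sends a neighbourhood of $P_0$ into $P_0'$. Write $f_0\simeq f_0'h$ with $f_0':P'_0\to\Gamma$ Lipschitz. A Lipschitz extension of $f_0'$ to $P'$, composed with $h$, is a competitor. In particular the infimum $m_0$ is finite. Given a minimizing sequence, let $K$ be the set from Lemma 2.3, so that $|K|=m_0$.

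Let $\Gamma'$ be obtained from $\Gamma$ by deleting some open edges. Consider a space $W$ with a map $\iota:\Gamma'\to W$. Attach to $W$ an abstract copy $\hat e$ of each deleted edge $e$, so that $\iota$ extends to $\Gamma$. We say that $W$ *spans for $\Gamma'$* if $\iota f_0'$ extends continuously over $P'$ after finitely many further arcs are attached to $W$.

Spanning is preserved by maps that commute with $\iota$ up to homotopy. Lipschitz approximation gives the following fact.

**(R)** Suppose $W$ spans and is obtained from an open subset of $\mathbb R^n$ by attaching finitely many cells along Lipschitz maps. Let $g:W\to\mathbb R^n$ be Lipschitz, with $g\iota$ equal to the inclusion. Then some competitor has its image in the union of $g(W)$, $\Gamma$ and finitely many segments.

Here each $\hat e$ is sent to $e$, and each further arc to a segment.

By Lemma 2.3, every neighbourhood of $K\cup\Gamma$ spans for $\Gamma$. **Choose $\Gamma'$ with as few edges as possible such that every neighbourhood of $X=K\cup\Gamma'$ spans for $\Gamma'$.** A map from $X$ to a CW complex extends to a neighbourhood of $X$. So the target of any such map spans.

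### Step 1: $K$ is $\Gamma'$-minimal and wet

Let $\phi$ be a Lipschitz map fixing $\Gamma'$. Apply (R) to $\phi g$, where $g$ comes from Lemma 2.2, and let $\varepsilon\to0$. This gives $|K|\le|\phi(K)|$, so $K$ is $\Gamma'$-minimal.

Suppose an edge $e$ of $\Gamma'$ is not contained in $K$. Let $\Gamma''$ be $\Gamma'$ without $e$, and let $U$ be any neighbourhood of $K\cup\Gamma''$. Cover $e\setminus U$ by a nonempty finite family of disjoint closed subarcs of $e\setminus K$.

Map $X$ by the identity off these subarcs, and send all but one of them to newly attached arcs. Send the last one to a path chosen so that the entire image of $e$ is homotopic to $\hat e$. This shows that $U$ spans for $\Gamma''$, contrary to the choice of $\Gamma'$.

So §§4–6 apply to $K$ and $\Gamma'$.

### Step 2: near each point of $K$, all blocks are trivial

Take the point to be $0$. Choose $\delta$ small in terms of $\mathbf C$, as specified below. Suppose nontrivial blocks accumulate at $0$. Then so do nontrivial blocks of a single type in a single horn. Homotopy of their paths divides $\{0,1,2,3\}$ into $m\ge2$ classes. Let $\Theta$ be the graph with two vertices and one edge for each class.

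Fix $k\ge2$ larger than the number of triangles of $P'$. Take a small cut $D$ at scale $r$, a neighbourhood $U$ of $X\setminus D$, and a set $\mathcal F$ of $3k$ of these gaps in $D$. Form the abstract union
$$W=U\ \cup\ (N\times[0,1])\ \cup\ Z_{\mathcal F},$$
attaching the two ends of the cylinder by the inclusion and by $p$. The map $p_{\mathcal F}$ and homotopy extension give a map $X\to W$. So $W$ spans.

We may assume each $Q_I$ is connected, by collapsing any other components to a point. After a homotopy of the attaching maps and of the wire, we may also assume that paths in the same class coincide.

Group the blocks into $k$ consecutive triples $S_1,\dots,S_k$. Let $W_0$ be obtained from $W$ by replacing each $S_l$ with a copy $\Theta_l$ of $\Theta$. In $W_0$, each page and the wire run along the edge of their class. Up to homotopy, $W$ is $W_0$ with the mapping cylinders of the maps $\Theta_l\to S_l$ attached. Include in $W_0$ the edges $\hat e$ and the further arcs, adding arcs if necessary to make it connected.

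The map $\pi_1\Theta_l\to\pi_1W_0$ is injective, because $W_0$ retracts onto $\Theta_l$. To construct the retraction, map a neighbouring copy of $\Theta$ onto $\Theta_l$ in the reverse direction. Choose in each page a half-disc whose diameter contains just these two copies, and send everything else to the appropriate vertex. The boundary of each half-disc then traverses one edge forwards and backwards, so the map extends over it.

By van Kampen's theorem and Lemma 8.2, we can apply Lemma 8.1 with $A=\pi_1W_0$, $G_l=\pi_1S_l$ and $F_l=\pi_1\Theta_l$.

Join the images of the vertices of $P'$ to a base point, using paths in $W_0$ for the vertices of $P'_0$. The spanning map then labels the oriented edges of $P'$ by elements of $G$. The product around each triangle is $1$, and the edges of $P_0'$ have labels in $A$. Since $k$ exceeds the number of triangles, some $\pi_l$ preserves all the triangle relations. It also fixes the labels on $P_0'$. As $\dim P'\le2$, the new labels define a spanning map that avoids the $l$-th mapping cylinder.

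Collapse each of the other triples to a segment. We conclude that
$$W'=U\cup(N\times[0,1])\cup Z'$$
spans, where $Z'$ is $Z$ with one segment of the ray replaced by $\Theta$. After a homeomorphism, we may take that segment to be $[r/4,3r/4]$. There are two cases.

*Case 1: some class not containing $0$ has one or two elements.* Along the slit, the pages of this class are detached from the other pages and from the wire. Their union is not stationary. So there is a Lipschitz map $Z'\to\mathbb R^n$, standard on $\partial D$ and on the rays, whose image has area at most $|Z|-c_0r^2$. The constant $c_0>0$ depends only on $\mathbf C$, and not on $\delta$.

Map $N\times[0,1]$ by the straight homotopy from the identity to $p$. In the horns, both lengths and displacements are $O(\delta r)$. So this costs area at most $C\delta^2r^2+o(r^2)$. Attaching homotopies from the rays back to the wire costs $o(r^2)$.

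On $U$ use the map of Lemma 2.2 with $\mathcal G=\Gamma'\cup N$. By taking $\varepsilon$ and $U$ small, we bound the area of its image by $|K\setminus D|+o(r^2)$. Since $|Z|=|K\cap D|+o(r^2)$, (R) gives
$$m_0\le|K|-c_0r^2+C\delta^2r^2+o(r^2).$$
We choose $\delta$ at the outset so that $C\delta^2<c_0/2$. This is then a contradiction for small $r$.

*Case 2: the classes are $\{0\}$ and $\{1,2,3\}$.* Let $e$ be the edge of $\Gamma'$ that contains this branch. In $W'$, the image of $e$ crosses exactly once an arc to which no $2$-cell is attached, and no other edge of $\Gamma'$ uses that arc.

Given any neighbourhood $U''$ of $X$, choose $D$ and $U$ so small that the natural map $W'\to\mathbb R^n$ takes values in $U''$. Redefine this map on the free arc, with values in $U''\cup\hat e$, so that the image of $e$ is homotopic to $\hat e$. Then $U''$ spans for $\Gamma'$ without $e$. Since $e\subset K$, this contradicts the choice of $\Gamma'$.

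### Step 3: construction of the minimizer

About each point of $K$, choose a cut $D$ that contains only trivial blocks. By Proposition 6.2 and (∗∗), $\Psi$ extends over every box with values in $K$. The Lipschitz constants are uniform, because box and block both have size comparable to $|I|$. We obtain a Lipschitz map $Z\to K$.

The cone $Z$ is Lipschitz contractible, and $N_Z^*\to N^*$ is a homotopy equivalence of graphs. So the inclusion $N^*\to K$ is Lipschitz null-homotopic. Lemma 4.3 gives a Lipschitz map $R_D$ that fixes $\Gamma'\cup(X\setminus D)$ and sends $X\cup\bar D$ into $X$. At an isolated point of $X$, collapsing a small ball gives a map with the same properties.

Cover $X$ by finitely many such sets $D_1,\dots,D_s$, and put $R=R_{D_s}\circ\dots\circ R_{D_1}$. Given $x\in X$, let $l$ be the first index with $x\in D_l$. The earlier maps fix $x$, so they send a neighbourhood of $x$ into $D_l$. The map $R_{D_l}$ sends it into $X$, and the later maps preserve $X$. Thus $R$ fixes $\Gamma'$ and sends a neighbourhood of $X$ into $X$.

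By (R), there is a competitor $f$ whose image lies in the union of $K$, $\Gamma$ and finitely many segments. Hence $|f(P)|=|K|=m_0$. Since $f(P)$ is compact and $K$ is the support of its area measure, $K\subset f(P)$. This proves Theorem B. ∎

**Remark 8.3.** In [DGM], deformations are defined on all of $\mathbb R^n$. Suppose $P\subset\mathbb R^n$, $P_0=P\cap\Gamma$ and $f_0$ is the inclusion. Our minimizer sends a neighbourhood of $P_0$ in $P$ into $\Gamma$. On a smaller neighbourhood it is homotopic to the retraction onto $\Gamma$. By changing it only within $\Gamma$, we can make it equal that retraction near $P_0$. It then extends to a Lipschitz map of $\mathbb R^n$ that fixes $\Gamma$. So Theorem B also holds in the class of [DGM].

## References

[A] W. K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).

[BDL] J. Bolte, A. Daniilidis, A. Lewis, The Łojasiewicz inequality for nonsmooth subanalytic functions with applications to subgradient dynamical systems, *SIAM J. Optim.* 17 (2007).

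[D1] G. David, Hölder regularity of two-dimensional almost-minimal sets in $\mathbb R^n$, *Ann. Fac. Sci. Toulouse* 18 (2009); $C^{1+\alpha}$-regularity for two-dimensional almost-minimal sets in $\mathbb R^n$, *J. Geom. Anal.* 20 (2010).

[D2] G. David, Should we solve Plateau's problem again?, arXiv:1207.4638.

[D3] G. David, A local description of 2-dimensional almost minimal sets bounded by a curve, arXiv:1901.10171.

[DL] G. David, C. Labourie, An existence theorem for sliding minimal sets, arXiv:2510.01905.

[DGM] C. De Lellis, F. Ghiraldin, F. Maggi, A direct approach to Plateau's problem, *J. Eur. Math. Soc.* 19 (2017); arXiv:1408.4047.

[DG] C. De Lellis, F. Glaudo, Boundary Plateau laws I, II, arXiv:2610.37559, arXiv:2610.37560.

[DP] T. De Pauw, Size minimizing surfaces, *Ann. Sci. Éc. Norm. Supér.* 42 (2009).

[DH] T. De Pauw, R. Hardt, Size minimization and approximating problems, *Calc. Var. PDE* 17 (2003).

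[DDG] G. De Philippis, A. De Rosa, F. Ghiraldin, A direct approach to Plateau's problem in any codimension, arXiv:1501.07109.

[Du] M. J. Dunwoody, The accessibility of finitely presented groups, *Invent. Math.* 81 (1985).

[EWW] T. Ekholm, B. White, D. Wienholtz, Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$, *Ann. of Math.* 155 (2002).

[ESV] M. Engelstein, L. Spolaor, B. Velichkov, (Log-)epiperimetric inequality and regularity over smooth cones for almost area-minimizing currents, arXiv:1802.00418.

[F] Y. Fang, Existence of minimizers for the Reifenberg Plateau problem, arXiv:1310.4690.

[La] C. Labourie, Weak limits of quasiminimizing sequences, arXiv:2002.08876.

[M] F. Morgan, Size-minimizing rectifiable currents, *Invent. Math.* 96 (1989).

[Se] Z. Sela, Acylindrical accessibility for groups, *Invent. Math.* 129 (1997).

[Si] L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, *J. Differential Geom.* 38 (1993).

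[T] J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, *Ann. of Math.* 103 (1976).

[W] B. White, Tangent cones to two-dimensional area-minimizing integral currents are unique, *Duke Math. J.* 50 (1983).
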